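\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\title{Global branches and limiting $V$-states in the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine how the branches of rotating vortex patches of the Euler equations in the disc end, for the symmetry $m=1$ and every area, and for every $m\geq2$ when the patch nearly fills the disc. The boundary of the patch stays analytic until it reaches the wall. The limiting patch adheres to the wall along $m$ arcs and leaves it at right angles. The one-fold branch continues through this contact and joins the Rankine vortex to the annulus lining the wall. More generally, the radially decreasing and increasing rearrangements of any nonconstant bounded vorticity are joined by a continuum of rotating rearrangements. We also obtain stable sets of nonradial solutions for every intermediate angular momentum, and we prove that the half-disc, an explicit rotating patch, is orbitally stable for all times.
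\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider an ideal fluid in the unit disc $\DD$, with no flow through the wall $\TT=\partial\DD$. Its vorticity obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=-\nabla^\perp G\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1),
\end{equation}
where $G$ is the inverse of $-\Delta$ with the Dirichlet condition. By Yudovich's theorem, a bounded initial vorticity generates a unique global solution, transported by a measure-preserving flow. The energy and the angular momentum
$$
E(\omega)=\int_\DD\omega\,G\omega\,dx,\qquad I(\omega)=\int_\DD|x|^2\omega\,dx
$$
are conserved. A vorticity $\omega$ is \emph{rotating}, with angular velocity $\Omega$, if $\omega(e^{-i\Omega t}x)$ solves \eqref{euler}. When $\omega=\chi_D$, the set $D$ is called a rotating patch, or $V$-state.

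In the plane, $m$-fold $V$-states were computed by Deem and Zabusky \cite{DZ} and obtained by local bifurcation from the disc in \cite{B,HMV}. The computations of \cite{WOZ} indicate that each branch with $m\ge3$ ends at a patch with right-angle corners. Hassainia, Masmoudi and Wheeler \cite{HMW} continued these branches until the relative angular velocity on the boundary becomes arbitrarily small. The possible singularities of Lipschitz $V$-states were classified in \cite{WZZ}. Huang, Tong and Zheng \cite{HTZ} recently constructed $V$-states with corners for $m\geq12$, without connecting them to the branches. The situation for translating pairs is similar. There is a global branch \cite{GH}, and touching pairs, known as Sadovskii patches, exist \cite{CJS,HT}, but the link between the two is listed as open in \cite{QZ}. We refer to \cite{H} for a recent account of the subject.

For the disc, de la Hoz, Hassainia, Hmidi and Mateu \cite{HHHM} proved that $m$-fold $V$-states bifurcate from the Rankine patch $\DD_b=\{|x|<b\}$ at
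$$
\Omega_m\triangleq\frac{m-1+b^{2m}}{2m},\qquad m\geq1 .
$$
The mode $m=1$ has no planar counterpart. They then followed the branches numerically and discovered a regime governed by the wall: for $b$ close to $1$ the patches approach $\TT$, and the limit appeared to touch it tangentially. They also asked whether explicit $V$-states exist in the disc.

Our first result identifies the limiting $V$-states in this regime, and for all $b$ when $m=1$. A set or a function is called \emph{$m$-fold} if it is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi/m$. Pairs $(\Omega,\omega)$, or $(\Omega,D)$, carry the topology of $\RR\times L^2(\DD)$.

\begin{definition}
A simply-connected $m$-fold $V$-state $D$ is \emph{attached} if $\partial D\cap\TT$ consists of $m$ arcs of positive length, and $\partial D\cap\DD$ consists of $m$ analytic arcs which are $C^1$ up to their endpoints and meet $\TT$ at right angles.
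\end{definition}

\begin{theorem}\label{thm1}
There is an absolute constant $\delta_0>0$ with the following property. Let $b\in(0,1)$, and assume that $m=1$, or that $m\geq2$ and $m(1-b^2)\leq\delta_0$. Then there is a connected set $\cB_m$ of nonradial $m$-fold $V$-states $(\Omega,D)$, with $|D|=\pi b^2$ and $0<\Omega<\frac12$, such that:
\begin{enumerate}
\item Each patch of $\cB_m$ is bounded by an analytic Jordan curve contained in $\DD$.
\item The closure of $\cB_m$ is compact, and $\overline{\cB_m}\setminus\cB_m$ consists of the point $(\Omega_m,\DD_b)$ and of a nonempty set of attached $V$-states.
\item $\cB_m$ is a whole connected component, for the $C^1$ topology on boundaries, of the set of nonradial $m$-fold $V$-states of area $\pi b^2$ bounded by a $C^1$ Jordan curve in $\DD$.
\end{enumerate}
\end{theorem}

The main difficulty is to exclude stagnation points on the boundary of the patch. Let $\Psi$ be the stream function in the rotating frame. The equation for $\Psi$ is invariant under all rotations of the plane, although the disc is not. The derivative of $\Psi$ along the rotations about any point of a symmetry axis therefore solves the linearized equation, and its values on the wall are explicit. Its nodal set shows that the center of curvature of the streamlines moves monotonically along the axis (Proposition \ref{curv}). This gives a lower bound for the velocity at the only places where a corner could form.

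\begin{remark}
In the range of Theorem $\ref{thm1}$, the free boundary of a limiting patch is perpendicular to the wall, and not tangent to it. For $m=1$ the branch reaches the wall however small the patch is. To our knowledge, the end of a branch issuing from the Rankine vortex had been identified in the literature only for the explicit family of Kirchhoff ellipses. We fix the area along the branch, whereas \cite{HHHM} fixes the conformal radius or the mean radius.
\end{remark}

\begin{remark}
The constant $\delta_0$ comes from a compactness argument. We do not treat $m\geq2$ for smaller $b$, where \cite{HHHM} observes singularities away from the wall, and we do not prove that $\cB_m$ is a curve.
\end{remark}

For $m=1$ the branch continues beyond the contact, and its global structure is not specific to patches. Given a nonconstant $\omega_0\in L^\infty(\DD)$, let $\cR$ be the set of its equimeasurable rearrangements. We denote by $\omega^\downarrow$ and $\omega^\uparrow$ the radially nonincreasing and nondecreasing ones.

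\begin{theorem}\label{thm2}
For every nonconstant $\omega_0\in L^\infty(\DD)$ there is a connected set $\cB\subset\RR\times\cR$ of nonradial rotating vorticities whose closure is compact and is given by
$$
\overline\cB=\cB\cup\big\{(\Omega_*,\omega^\downarrow),(\Omega_*,\omega^\uparrow)\big\},\qquad\Omega_*\triangleq\frac1{2\pi}\int_\DD\omega_0\,dx .
$$
If $\omega_0=\chi_{\DD_b}$, each patch of $\cB$ is either the interior of an analytic Jordan curve in $\DD$, or an attached $V$-state, or the exterior in $\DD$ of such a curve. All three cases occur.
\end{theorem}

Thus every nonconstant, bounded, radially monotone vortex in the disc is a bifurcation point, with no regularity or spectral assumption. We break the radial symmetry by a small harmonic term, continue the resulting solutions in $\Omega$, and then remove the perturbation. The radial states that survive in the limit inherit a positivity property which forces them to be monotone.

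Our last result concerns stability. A set $\cM\subset L^\infty(\DD)$ is \emph{stable} if for every $\eps>0$ there is $\eta>0$ such that any bounded solution of \eqref{euler} with $\dist_{L^2}(\omega(0),\cM)<\eta$ satisfies $\dist_{L^2}(\omega(t),\cM)<\eps$ for all $t\in\RR$.

\begin{theorem}\label{thm3}
The following holds true.
\begin{enumerate}
\item Let $\omega_0\in L^\infty(\DD)$ be nonconstant and $I(\omega^\downarrow)<I_0<I(\omega^\uparrow)$. The nonradial maximizers of $E$ on $\{\omega\in\cR:I(\omega)=I_0\}$ form a nonempty, compact and stable set of rotating vorticities.
\item The half-disc $\DD_+=\DD\cap\{x_1>0\}$ is an attached $V$-state with $\Omega=\frac14$, and the set of its rotations is stable.
\end{enumerate}
\end{theorem}

\begin{remark}
That $\DD_+$ rotates is elementary, since $\chi_{\DD_+}$ is an odd steady state plus a constant. The content of $(2)$ is the stability of this single orbit, for all times and without symmetry assumptions. The results of \cite{Tang,CJ} for noncircular $V$-states in the plane assume that the perturbed patch remains confined. For stable sets of concentrated rotating patches in the disc, see \cite{CWWZ}.
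\end{remark}

Several of our tools have precedents. Angular monotonicity is used in \cite{HMW,HTZ}. Locating critical points through the nodal sets of derivatives is classical \cite{CC}; see \cite{Sad} for a recent nodal analysis of Sadovskii vortices. Inequality \eqref{pos}, combined with a one-dimensional blow-up limit, is used for vortex rings by Qin and Zhan \cite{QZ}, and Lemma \ref{flat} is an argument of the same type. The logarithmic mechanism behind right angles is known from \cite{ASW,HT,HTZ}. The passage from maximality to stability follows Burton \cite{Bu2}.

\medskip
{\bf Notation.} We write $x=re^{i\theta}$, and the subscripts $1,2,r,\theta,y$ on $\Psi$ denote derivatives. The letters $C$ and $\kappa$ stand for positive constants which may change from line to line. A continuum is a compact connected set.

\section{Preliminaries and background}

\subsection{Classical facts}\label{facts}
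The operator $G$ maps $L^p$ into $W^{2,p}$ for $1<p<\infty$. Its kernel, at $x=re^{i\theta}$ and $x'=r'e^{i\theta'}$, is
\begin{equation}\label{green}
\frac1{4\pi}\log\Big(1+\frac{(1-r^2)(1-r'^2)}{|x-x'|^2}\Big)=\frac1{2\pi}\Big(-\log r_>+\sum_{n\geq1}G_n(r,r')\cos n(\theta-\theta')\Big),
\end{equation}
with $r_<=\min(r,r')$, $r_>=\max(r,r')$ and $G_n=\frac1n\big((r_</r_>)^n-(rr')^n\big)$. We shall use the following results.
\begin{enumerate}
\item[(F1)] \cite{Bu1} The weak closure $\overline\cR$ of $\cR$ in $L^2$ is convex, weakly compact and invariant under rearrangement. The set $\cR$ is strongly closed, and the weak and strong topologies agree on it. If $F$ is bounded and its level sets are negligible, then $\int\omega F$ has a unique maximizer on $\overline\cR$. It lies in $\cR$ and equals $f(F)$ with $f$ bounded and nondecreasing.
\item[(F2)] \cite{Br} Let $K$ be a nonempty closed convex subset of a Banach space, and let $T:[a,a']\times K\to K$ be continuous with relatively compact range. Then $\{(t,x):T(t,x)=x\}$ contains a continuum meeting $t=a$ and $t=a'$.
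\item[(F3)] \cite{Al} If a metric continuum $\cC$ meets two disjoint closed sets $A$ and $B$, then $\cC\setminus(A\cup B)$ has a connected subset whose closure meets both $A$ and $B$.
\item[(F4)] If $-\Delta\Psi=\chi_{\{\Psi>0\}}-\beta$ with $\beta$ constant, then $\{\Psi=0\}$ is an analytic curve near each of its points where $\nabla\Psi\neq0$. Indeed, tangential differentiation after a partial hodograph transform shows that the curve is smooth. Then $\Psi$ is smooth up to it from each side, and \cite{KNS} applies, as in \cite{HMW}.
\end{enumerate}

\subsection{Monotone solutions}
Fix $m\geq1$ and a class $\cR$, and set $S\triangleq\{0<r<1,\ 0<\theta<\pi/m\}$. Let $K_m$ be the convex, weakly compact set of the $m$-fold $\omega\in\overline\cR$ with $\partial_\theta\omega\leq0$ in $S$. To $\omega\in K_m$, $\Omega\in\RR$ and $\eps\geq0$ we associate
\begin{equation}\label{Psi}
\Psi\triangleq G\omega+\frac\Omega2(r^2-1)+\eps r^m\cos m\theta+c,\qquad u\triangleq-\Psi_\theta .
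\end{equation}
Then $-\Delta\Psi=\omega-2\Omega$. The constant $c$ plays no role until Subsection \ref{patches}.

\begin{definition}
The pair $(\Omega,\omega)$ is an \emph{$\eps$-solution} if $\omega$ maximizes $\omega'\mapsto\int\omega'\Psi$ on $\overline\cR$. It is \emph{proper} if $\eps>0$ or $\omega$ is nonradial. We denote by $\cV_m$ the set of nonradial $0$-solutions. A \emph{limit solution} is a weak limit of proper $\eps_n$-solutions with $0\leq\eps_n\to0$.
\end{definition}

Along such a sequence $\nabla\Psi$ converges uniformly, so a limit solution is a $0$-solution.

The function $u$ is continuous and superharmonic in $S$. It vanishes on the straight sides and equals $\eps m\sin m\theta$ on the arc. Hence $u>0$ in $S$ whenever $\eps>0$ or $\omega$ is nonradial, and the level sets of $\Psi$ are then negligible. By (F1), a proper solution satisfies $\omega=f(\Psi)\in\cR$. When $\eps=0$, the velocity in the rotating frame is $-\nabla^\perp\Psi$. Since $f(\Psi)\nabla^\perp\Psi$ is divergence-free, the elements of $\cV_m$ are rotating vorticities.

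\begin{lemma}\label{measure}
Let $(\Omega,\omega)$ be a proper solution or a limit solution. Then $\omega\in\cR$, and there is a Radon measure $\nu\geq0$ on $S$ such that $\nabla\omega=\nabla\Psi\,\nu$ and
\begin{equation}\label{pos}
\int_S\zeta^2\,d\nu\leq\int_S|\nabla\zeta|^2dx,\qquad\zeta\in C^1_c(S).
\end{equation}
Moreover, let $w\in H^1(S)\cap C(\overline S)$ solve $-\Delta w=w\nu$, and let $O$ be a component of $S\cap\{w\neq0\}$ with $w=0$ on $\partial O$. Then $O=S$.
\end{lemma}

\begin{proof}
For a proper solution, $\Psi$ is $C^1$ and has no critical point in $S$. The coarea formula gives $\nabla\omega=\nabla\Psi\,\nu$ with $\nu=\int|\nabla\Psi|^{-1}\mathcal H^1|_{\{\Psi=t\}}\,df(t)$. Thus $-\Delta u=u\nu$, and testing with $\zeta^2/u$ yields
$$
\int\zeta^2d\nu=\int|\nabla\zeta|^2-\int|\nabla\zeta-\zeta u^{-1}\nabla u|^2 .
$$
This proves \eqref{pos}. Along a sequence of proper solutions, \eqref{pos} bounds the measures locally, and we take for $\nu$ a weak limit. The vorticities are then locally bounded in $BV(S)$. They converge strongly in $L^2$, so the limit lies in $\cR$.

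By \eqref{pos}, $Q(\zeta)=\int|\nabla\zeta|^2-\int\zeta^2d\nu$ extends to a continuous nonnegative quadratic form on $H^1_0(S)$. Let $w_0=|w|\chi_O$. The functions $(w_0-\eta)_+$ are continuous, compactly supported in $O$, and tend to $w_0$ in $H^1$ as $\eta\downarrow0$. Testing the equation with them gives $Q(w_0)=0$. Hence $w_0$ minimizes $Q$, and $-\Delta w_0=w_0\nu\geq0$ in $S$. The strong maximum principle gives $w_0>0$ in $S$.
\end{proof}

The problem is invariant under the \emph{duality} which replaces $\Omega$, $\omega$ and $\Psi$ by $-\Omega$, $-\omega(r,\frac\pi m-\theta)$ and $-\Psi(r,\frac\pi m-\theta)$, and $\cR$ by $-\cR$.

Let $\gamma\triangleq\partial S\cap\{x_2>0\}$, oriented counterclockwise. For $m=1$ it is the upper half of $\TT$. For $m\geq2$ it is an arc of $\TT$ followed by the side $\theta=\pi/m$. We set
$$
g(\theta)\triangleq\Psi_r(1,\theta),\qquad w_t\triangleq\Psi_2+tu,\quad t\in\RR .
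$$

\begin{lemma}\label{signs}
Let $(\Omega,\omega)\in\cV_m$. Then the following holds true.
\begin{enumerate}
\item The function $g$ is strictly increasing on $[0,\pi/m]$.
\item The closure of each component $O$ of $S\cap\{w_t\neq0\}$ contains a point of $\gamma$ where $\Psi_r$ has the strict sign of $w_t|_O$.
\item $\Psi_r$ takes both signs on $\gamma$, and $\operatorname{ess\,inf}\omega<2\Omega<\operatorname{ess\,sup}\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Hopf's lemma, $u\geq\kappa(1-r)$ near each point of the open arc. We integrate in $\theta$, divide by $1-r$ and let $r\to1$.

(2) We have $-\Delta w_t=w_t\nu$ in $S$. On $\partial S$, the function $w_t$ vanishes on the horizontal axis and equals $\Psi_r\sin\theta$ on $\gamma$. If the claim failed, $w_t$ would vanish on $\partial O$. Lemma \ref{measure} would give $O=S$ and so $g\equiv0$, against (1).

(3) At a fixed point of $S$, $w_t$ has the sign of $t$ when $|t|$ is large. So the first claim follows from (2). If $2\Omega\leq\operatorname{ess\,inf}\omega$, then $\Psi$ is superharmonic. Hence $g\leq0$, and $\Psi(r,\pi/m)=\min_{|x|\leq r}\Psi$ is nonincreasing. This gives $\Psi_r\leq0$ on $\gamma$, a contradiction. The other inequality follows by duality.
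\end{proof}

\subsection{The case of patches}\label{patches}
If $\omega_0=\chi_{\DD_b}$, then $\overline\cR=\{0\leq\omega\leq1,\ \int\omega=\pi b^2\}$. We fix $c$ in \eqref{Psi} by
$$
|\{\Psi>0\}|\leq\pi b^2\leq|\{\Psi\geq0\}| .
$$
Since $\Psi$ is continuous and $\DD$ is connected, $c$ is unique. It therefore depends continuously on the solution. A solution equals $1$ where $\Psi>0$ and $0$ where $\Psi<0$. We write
$$
\alpha\triangleq1-2\Omega,\qquad\beta\triangleq2\Omega .
$$
For an element of $\cV_m$, Lemma \ref{signs} gives $\alpha,\beta>0$. Its patch is $D=\{\Psi>0\}$, and
$$
\Delta\Psi=-\alpha\ \text{ in }D,\qquad\Delta\Psi=\beta\ \text{ in }U\triangleq\{\Psi<0\},\qquad\Psi=c\ \text{ on }\TT .
$$
Here $\nu=|\nabla\Psi|^{-1}\mathcal H^1|_\Gamma$, with $\Gamma\triangleq\DD\cap\{\Psi=0\}$. Since $u>0$, the set $\Gamma\cap S$ is a graph:
\begin{equation}\label{graph}
\Gamma\cap S=\big\{\theta=\vartheta(r):\ \Psi(r,0)>0>\Psi(r,\pi/m)\big\}.
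\end{equation}
After adding $1$ to the vorticity and $\frac12$ to the angular velocity, the duality maps patches to patches. It exchanges $D$ with $U$, $\alpha$ with $\beta$, and $c$ with $-c$.

\section{Global continuation}

\subsection{A continuum of limit solutions}
\begin{proposition}\label{cont}
Let $m\geq1$, let $\omega_0$ be nonconstant and set $R_0=\|\omega_0\|_{L^\infty}$. There is a continuum $\cC$ of limit solutions containing $(-R_0,\omega^\downarrow)$ and $(R_0,\omega^\uparrow)$.
\end{proposition}

\begin{proof}
For $\eps>0$, $|\Omega|\leq R_0$ and $\omega\in K_m$, let $T_\eps(\Omega,\omega)=f(\Psi)$ be the maximizer given by (F1) for the function \eqref{Psi}. It lies in $K_m\cap\cR$. The uniqueness in (F1) shows that $T_\eps$ is continuous from the weak topology to the weak one, and hence to the strong one. By (F2), there is a continuum of $\eps$-solutions meeting $\Omega=-R_0$ and $\Omega=R_0$.

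The space $[-R_0,R_0]\times K_m$ is compact and metrizable for the weak topology. Along a sequence $\eps\to0$, these continua converge in the Hausdorff sense to a continuum $\cC$ of limit solutions. By Lemma \ref{measure}, $\cC\subset\RR\times\cR$, so it is also a continuum for the strong topology. A point of $\cC$ with $\Omega=-R_0$ is radial by Lemma \ref{signs}. Its function $\Psi$ is strictly superharmonic, hence strictly decreasing in $r$, and so $\omega=\omega^\downarrow$. The other end is similar.
\end{proof}

\subsection{Radial limit solutions}
\begin{lemma}\label{rad1}
Let $m=1$. A radial limit solution satisfies $\omega=\omega^\downarrow$ or $\omega=\omega^\uparrow$. If it belongs to $\overline{\cV_1}$, then $\Omega=\Omega_*$.
\end{lemma}

\begin{proof}
The function $w=\Psi_2=\Psi_r(r)\sin\theta$ solves $-\Delta w=w\nu$ in $S$. If $\Psi_r$ took both signs, some component $O\neq S$ of $\{w\neq0\}$ would have $w=0$ on $\partial O$, against Lemma \ref{measure}. So $\Psi_r$ has one sign. Since $\nabla\omega=\nabla\Psi\,\nu$, the function $\omega\in\cR$ is radially monotone.

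On $\cV_1$ we have $g(0)<0<g(\pi)$ by Lemma \ref{signs}. A radial point of $\overline{\cV_1}$ therefore has $g\equiv0$, and this gives $\int_\DD(\omega-2\Omega)=0$.
\end{proof}

\begin{lemma}\label{radm}
Let $m(1-b^2)<1$. If $(\Omega,\DD_b)$ is a limit solution, then $\Omega\leq\Omega_m$, $c<0$, and $\Psi$ vanishes only on the circle $r=b$, where $\Psi_r<0$. If it belongs to $\overline{\cV_m}$, then $\Omega=\Omega_m$.
\end{lemma}

\begin{proof}
On the circle $r=b$ we have $\Psi=0$ and $\Psi_r=-\alpha b/2$. The relation $\nabla\omega=\nabla\Psi\,\nu$ gives $\alpha>0$ and $\nu\geq\nu_0\triangleq\frac2{\alpha b}\mathcal H^1|_{r=b}$. The function $\zeta=G_m(r,b)\sin m\theta\in H^1_0(S)$ satisfies
\begin{equation}\label{zeta}
-\Delta\zeta=\frac{\alpha}{G_m(b,b)}\,\zeta\,\nu_0 .
\end{equation}
Thus \eqref{pos} gives $\alpha\geq G_m(b,b)=(1-b^{2m})/m$, that is, $\Omega\leq\Omega_m$. With $d=1-b^2$, this implies $\beta\leq1-d+\frac{m-1}2d^2$. From $\Psi(b)=0$ we then get
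$$
4c=\beta d+(1-d)\log(1-d)\leq-\tfrac12d^2(1-md)<0 .
$$
Since $r\Psi_r$ is negative on $(0,b]$ and monotone on $[b,1]$, the function $\Psi$ has no other zero.

Suppose now that our solution is the limit of a sequence in $\cV_m$. The curves $\Gamma_n$ converge in $C^1$ to the circle. Normalize $u_n$ by $\|u_n\|_{L^\infty}=1$. It is the Green potential of the bounded density $u_n/|\nabla\Psi_n|$ on $\Gamma_n$, so the sequence is equicontinuous. A uniform limit is a nonzero function $\tilde u\geq0$ on $S$ with $-\Delta\tilde u=\tilde u\,\nu_0$ and $\tilde u=0$ on $\partial S$. Testing with $\zeta$ and using \eqref{zeta} gives $\alpha=G_m(b,b)$.
\end{proof}

\section{Geometry of the $V$-states and the one-fold branch}

In the first two subsections, $(\Omega,D)\in\cV_m$ is a patch and $m\geq1$ is arbitrary.

\subsection{Curvature of the streamlines on the axis}
Let $\Lambda=(-1,1)$ if $m=1$, and $\Lambda=(0,1)$ if $m\geq2$. We regard $\Lambda$ as a part of the horizontal axis, and write $\Psi(x)$, $\Psi'(x)$ for the restriction of $\Psi$ to this axis and its derivative. Let $N=\{x\in\Lambda:\Psi(x)=0\}$. We consider the hypothesis
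\begin{equation}\tag{H}\label{H}
\text{along $\gamma$, the function $\Psi_r$ never takes a negative value after a positive one.}
\end{equation}
For $m=1$ it always holds, because $g$ is increasing.

\begin{proposition}\label{curv}
Assume \eqref{H}, and let $p\in(0,1)$ satisfy $\Psi(p)>0$ and $\Psi'(p)=0$. Then $\Psi$ is nondecreasing on $[0,p]$ and nonincreasing on $[p,1]$. On the closure of the component of $\Lambda\setminus N$ containing $p$, we have
\begin{equation}\label{speed}
|\Psi'(x)|\geq\frac\alpha2|x-p| .
\end{equation}
\end{proposition}

\begin{proof}
Near a point $x\in\Lambda\setminus N$, the function $\Psi$ is smooth and $u$ is harmonic. Hopf's lemma gives
\begin{equation}\label{hopf}
k(x)\triangleq\partial_2u(x)=\Psi'(x)-x\Psi_{22}(x)>0 .
\end{equation}
So $-\Psi_2/u$ extends continuously to this point, with the value $s(x)\triangleq-\Psi_{22}(x)/k(x)$. Geometrically, $1/s(x)$ is the center of curvature of the streamline through $x$.

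We claim that $s$ is nondecreasing on $\Lambda\setminus N$. Otherwise there are $x<x'$ and $t$ with $s(x)>t>s(x')$. In $S$ we then have $w_t<0$ near $x$ and $w_t>0$ near $x'$. By Lemma \ref{signs}(2), there is an arc in $S\cap\{w_t<0\}$ from $x$ to a point $z_-\in\gamma$ where $\Psi_r<0$. Likewise, there is an arc in $S\cap\{w_t>0\}$ from $x'$ to a point $z_+\in\gamma$ where $\Psi_r>0$. By \eqref{H}, the points $x,x',z_-,z_+$ lie in this order on the Jordan curve $\partial S$. The two arcs must then meet, which is impossible.

Now $1-xs(x)=\Psi'(x)/k(x)$, so $s(p)=1/p$. By the claim, outside $N$ we have $\Psi'>0$ on $(0,p)$ and $\Psi'<0$ on $(p,1)$. As $\Psi'=0$ almost everywhere on $N$, the monotonicity of $\Psi$ follows.

The claim also gives $(x-p)(s(x)-1/p)\geq0$. By \eqref{hopf}, this reads $\Psi_{22}\geq\Psi'/(x-p)$. On the component containing $p$ we deduce
$$
\frac{\big((x-p)\Psi'\big)'}{x-p}\leq\Psi_{11}+\Psi_{22}=-\alpha .
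$$
Integrating from $p$ gives $(x-p)\Psi'\leq-\frac\alpha2(x-p)^2$.
\end{proof}

\subsection{Contact with the wall}
\begin{proposition}\label{contact}
Assume that $c=0$ and $g(0)<0<g(\pi/m)$, and let $\theta_0\in(0,\pi/m)$ be the zero of $g$. Then the function $\vartheta$ of \eqref{graph} is defined for $r$ near $1$, it tends to $\theta_0$ as $r\to1$, and
$$
|\vartheta'(r)|\leq\frac C{|\log(1-r)|}\cdot
$$
\end{proposition}

\begin{proof}
The first two claims hold because $\Psi/(1-r)\to-g$ uniformly as $r\to1$. We use the conformal coordinates $\xi=\theta-\theta_0$ and $y=-\log r$, in which $\Gamma$ is a graph $\xi=\xi(y)$. The odd extension of $\Psi$ in $y$ has a bounded Laplacian, so its Hessian is locally in BMO. The diagonal entries of the Hessian have zero mean on each disc $B_\varrho$ centered at the origin, and $\nabla\Psi(0)=0$. Let $a_\varrho$ be the mean of the off-diagonal entry. The John--Nirenberg and Morrey inequalities give, for small $\varrho$,
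\begin{equation}\label{bmo}
|\Psi-a_\varrho\,\xi y|\leq C\varrho^2,\qquad|\Psi_y-a_\varrho\,\xi|\leq C\varrho\qquad\text{in }\overline{B_\varrho}.
\end{equation}
In particular $|\Psi(0,y)|\leq Cy^2$. Since $u\geq\kappa y$ by Hopf's lemma, we obtain $|\xi(y)|\leq C_1y$. We now apply \eqref{bmo} at the point $(\xi(y),y)$ with $\varrho=(C_1+1)y$. The first inequality gives $|a_\varrho\,\xi(y)|\leq Cy$, and the second then gives
$$
|\Psi_y|\leq Cy\quad\text{on }\Gamma .
$$

In these coordinates, $-\Delta u$ is the measure $e^{-2y}dy$ carried by $\Gamma$. Fix a small half-disc centered at the origin. Since $\Gamma$ lies in the cone $|\xi|\leq C_1y$, the Green function of this half-disc is at least $\kappa yy'/(y+y')^2$ at two points of $\Gamma$ with heights $y,y'\leq y_0$, if $y_0$ is small. As $u\geq0$, we get on $\Gamma$, for small $y$,
$$
u\geq\kappa\int_y^{y_0}\frac{yy'}{(y+y')^2}\,dy'\geq\kappa\,y\log\frac1y\cdot
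$$
We conclude with $|\xi'(y)|=|\Psi_y|/u$.
\end{proof}

\subsection{Classification for $m=1$}
\begin{proposition}\label{class}
Let $(\Omega,D)\in\cV_1$ be a patch. If $c\neq0$, then $\Gamma$ is an analytic Jordan curve in $\DD$. The patch is its interior if $c<0$ and its exterior if $c>0$. If $c=0$, then $D$ is attached.
\end{proposition}

\begin{proof}
The maximum of $\Psi$ over $\overline\DD$ is positive, and it is attained at a point $p\in[0,1]$ of the axis. We have $p\neq1$ because $g(0)<0$, and $p\neq0$ by \eqref{hopf}. By duality, the minimum is negative and is attained at some $q\in(-1,0)$.

We apply Proposition \ref{curv} to the solution and to its dual. It shows that $\Psi$ is monotone on each of $[-1,q]$, $[q,p]$ and $[p,1]$. The zero set in each interval is therefore empty or a segment. By \eqref{speed}, $\Psi'\neq0$ at one end of this segment, which thus reduces to a simple zero. There is always a zero $x_0\in(q,p)$. There is one in $(p,1)$ exactly when $c<0$, and one in $(-1,q)$ exactly when $c>0$.

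Since $u\neq0$ off the axis, $\nabla\Psi$ does not vanish on $\Gamma$, and $\Gamma$ is analytic by (F4). By \eqref{graph}, $\Gamma\cap S$ is a single arc starting at $x_0$. If $c\neq0$ it ends at the other zero, and it forms a Jordan curve with its reflection. If $c=0$ it ends perpendicularly at $e^{i\theta_0}$, by Proposition \ref{contact}. In that case $\partial D\cap\TT=\{|\theta|\leq\theta_0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We apply (F3) to the continuum of Proposition \ref{cont} for $m=1$, with $A=\{\omega=\omega^\downarrow\}$ and $B=\{\omega=\omega^\uparrow\}$. By Lemma \ref{rad1}, the resulting connected set lies in $\cV_1$. Let $\cB$ be the component of $\cV_1$ containing it. Its closure is compact, because $\Omega$ is bounded on $\cV_1$ and limit solutions lie in $\RR\times\cR$. The nonradial points of $\overline\cB$ belong to $\cV_1$, and hence to $\cB$. By Lemma \ref{rad1}, its radial points are exactly $(\Omega_*,\omega^\downarrow)$ and $(\Omega_*,\omega^\uparrow)$.

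For patches, the alternative is Proposition \ref{class}. We have $c<0$ at the first end by Lemma \ref{radm}, and $c>0$ at the second by duality. So $c$ takes both signs on the connected set $\cB$, and it vanishes somewhere on it. \qed

\section{$m$-fold $V$-states close to the wall}

In the first three subsections $m\geq2$, and we use the coordinates $(\theta,y)$ with $y=-\log r$. We consider a patch $(\Omega,D)\in\cV_m$ such that
\begin{equation}\label{thin}
c\leq0,\qquad m\ell\leq\delta,\qquad\text{where }\ell\triangleq\sup_Uy .
\end{equation}
Here $\delta\leq\frac1{60}$ is a small absolute constant, and all the constants in these subsections are absolute. Our aim is to check \eqref{H} for the dual solution and to improve the bound on $\ell$.

\subsection{Thickness of the irrotational layer}
We have
$$
\Psi=c+\frac\alpha4(1-r^2)-\varphi,\qquad\varphi\triangleq G\chi_U\geq0 .
$$
In complex notation, write $\varphi(z)=\Phi(z^m)$. Then $|\Delta\Phi|\leq Cm^{-2}$, and $\Delta\Phi$ vanishes outside a set of area at most $m|U|$. Since $G$ maps $L^3$ into $C^1$, we get $\|\nabla\varphi\|_{L^\infty}\leq Cm^{-1}(m|U|)^{1/3}$.

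By Lemma \ref{signs}, $\Psi_r>0$ at some point of $\gamma$. This point has $y\leq\ell$, because $\Psi$ is superharmonic in the disc $\{y>\ell\}$, and so is nonincreasing in $r$ there along the ray $\theta=\pi/m$. Hence $\alpha\leq4\|\nabla\varphi\|_{L^\infty}$. As $|U|\leq2\pi\ell$, we obtain
\begin{equation}\label{grad}
\alpha+\|\Psi_r\|_{L^\infty}\leq\frac Cm\big(m|U|\big)^{1/3}\leq C(m\ell)^{1/3}.
\end{equation}

Let $H(\theta)\triangleq\sup\{y:(\theta,y)\in U\}$, with $H(\theta)=0$ if this set is empty. The function $H$ is even, $2\pi/m$-periodic, nondecreasing on $[0,\pi/m]$ and bounded by $\ell$. Set $h_0\triangleq H(\frac\pi{2m})$.

\begin{lemma}\label{flat}
If $\delta$ is small enough, then $h_0^2\leq C|c|$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions, with $m$ and $b$ allowed to vary, such that $\eta\triangleq\sqrt{m\ell}\to0$, $h_0>0$ and $c/h_0^2\to0$. We omit its index. Choose $\theta_*\in[\frac\pi{2m},\frac\pi m]$ such that
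$$
H(\theta)-\eta\theta\leq H(\theta_*)-\eta\theta_*+\eta h_0\quad\text{on this interval},
$$
and set $h=H(\theta_*)\geq h_0$. Taking $\theta=\frac\pi{2m}$ gives $\theta_*-\frac\pi{2m}\leq(\eta+\eta^2)/m$. So the distance from $\theta_*$ to the sides of $S$ is at least $\frac\pi{4m}$, which is much larger than $h$. Moreover,
\begin{equation}\label{wedge}
H(\theta)\leq h+\eta h+\eta|\theta-\theta_*|\qquad\text{for all }\theta\in\RR .
\end{equation}
Indeed, on $[-\frac\pi{2m},\frac\pi m]$ this follows from the choice of $\theta_*$ and from monotonicity. Elsewhere $\eta|\theta-\theta_*|\geq\ell$.

Set $\psi(X,Y)=h^{-2}\Psi(\theta_*+hX,hY)$ for $Y\geq0$. Then
$$
\Delta\psi=e^{-2hY}\big(\chi_{\{\psi<0\}}-\alpha\big),\qquad\psi(X,0)=c/h^2\to0,\qquad\psi(0,1)=0 .
$$
By \eqref{wedge}, $\{\psi<0\}\subset\{Y\leq2+\eta|X|\}$. On the latter set, $P=9+\frac12X^2-Y^2$ is at least $1+\frac14X^2$. The function $\psi+P$ is superharmonic in $\{\psi<0\}$, nonnegative on its boundary and positive at infinity. Hence $\psi\geq-9-\frac12X^2$ everywhere. Harnack's inequality, in the interior and at the flat boundary, now bounds $\psi$ locally. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}(\{Y\geq0\})$ to a function $\psi_\infty$.

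For $X\geq0$, the point $(X,H(\theta_*+hX)/h)$ is a zero of $\psi$. By \eqref{wedge} and monotonicity, it converges to $(X,1)$, locally uniformly in $X$. Therefore the nonnegative superharmonic function $-\partial_X\psi_\infty$ vanishes on a half-line, and so it vanishes identically. Thus $\psi_\infty$ depends only on $Y$, and it vanishes at $0$ and $1$. Since $\alpha\to0$ by \eqref{grad}, we have $0\leq\psi_\infty''\leq1$, and
$$
0\leq\psi_\infty'(1)=\int_0^1Y\psi_\infty''\,dY\leq\frac12\cdot
$$

In the new variables, $\nu=e^{-2hY}|\nabla\psi|^{-1}\mathcal H^1|_{\{\psi=0\}}$. Bounding $\mathcal H^1$ from below by $dX$ and passing to the limit in \eqref{pos}, we find
$$
2\int\zeta(X,1)^2dX\leq\iint|\nabla\zeta|^2dXdY,\qquad\zeta\in C^1_c\big((0,\infty)^2\big).
$$
Choose $\zeta_1,\zeta_2\in C_c^1(0,\infty)$ with $\zeta_1\neq0$, $\zeta_2(1)=1$ and $\int\zeta_2'^2<2$. This is possible because the infimum of the last integral is $1$. The inequality fails for $\zeta=\zeta_1(X/L)\zeta_2(Y)$ when $L$ is large.
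\end{proof}

\subsection{Monotonicity on the ray $\theta=0$}
\begin{lemma}\label{crest}
If $\delta$ is small enough, then $\Psi_y(0,y)>0$ at every $y>0$ where $\Psi(0,y)\geq0$.
\end{lemma}

\begin{proof}
The function $c-\varphi$ is subharmonic, and its maximum on each circle is attained at $\theta=0$. By the three circles theorem, $M(y)=c-\varphi(0,y)$ is convex, so $M'(y)\geq(M(y)-c)/y$. Since $\Psi(0,y)=M(y)+\frac\alpha4(1-e^{-2y})$, this gives
\begin{equation}\label{conv}
y\,\Psi_y(0,y)\geq\Psi(0,y)-c-\alpha y^2 .
\end{equation}
In the disc $\{y>\ell\}$ we also have
\begin{equation}\label{inner}
\Psi=\frac\alpha4\big(e^{-2\ell}-e^{-2y}\big)+W,
\end{equation}
where $W$ is harmonic, nonnegative and $m$-fold. Its mean is that of $\Psi$ on $\{y=\ell\}$, which is at most $\alpha\ell/2$ because $c-\varphi\leq0$. We distinguish three ranges.

$\bullet$ {\it The range $y\leq2h_0$.} Lemma \ref{flat} gives $\Psi(0,y)-c\geq|c|\geq y^2/C$. By \eqref{grad}, this exceeds $\alpha y^2$ when $\delta$ is small, and \eqref{conv} applies.

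$\bullet$ {\it The range $2h_0<y\leq\frac1{30m}$.} In the rectangle $|\theta|<\frac\pi{2m}$, $h_0<y<\frac1m$, the function $\Psi$ is nonnegative and superharmonic. On the side $y=\frac1m$ it is at least $\frac\alpha{12m}$, by \eqref{inner}. Hence
$$
\Psi\geq\frac\alpha{12m}\,\frac{\sinh m(y-h_0)}{\sinh1}\,\cos m\theta .
$$
Thus $\Psi(0,y)\geq\alpha y/30>\alpha y^2$, and \eqref{conv} applies again.

$\bullet$ {\it The range $y>\frac1{30m}$.} Here $m(y-\ell)\geq\frac1{60}$. The Fourier coefficients of $W$ on $\{y=\ell\}$ are bounded by twice its mean, so
$$
|W_y|\leq\alpha\ell\sum_{j\geq1}jm\,e^{-jm(y-\ell)}\leq C\alpha\delta e^{-my}\leq C\alpha\delta e^{-2y}.
$$
By \eqref{inner}, $\Psi_y\geq\alpha e^{-2y}(\frac12-C\delta)>0$.
\end{proof}

\subsection{A priori description}
We now fix $\delta$ so that the two lemmas hold and so that \eqref{grad} gives $\beta\geq\frac12$.

\begin{proposition}\label{apriori}
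Assume \eqref{thin}. Then the following holds true.
\begin{enumerate}
\item On each of the rays $\theta=0$ and $\theta=\pi/m$, the function $\Psi$ is positive up to a simple zero, and negative from there to the wall. On the first ray, this zero lies on the wall exactly when $c=0$.
\item If $c<0$, then $D$ is bounded by an analytic Jordan curve in $\DD$. If $c=0$, then $D$ is attached.
\item $m\ell\leq C\big(m(1-b^2)\big)^{1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with the ray $\theta=0$. If $c<0$, Lemma \ref{crest} shows that $\Psi$ has a single zero $r=R\in(0,1)$, and that $\Psi_r<0$ on $(0,R]$. If $c=0$, then $h_0=0$ by Lemma \ref{flat}. So $\Psi$ is positive and superharmonic for $|\theta|<\frac\pi{2m}$, and $g(0)<0$ by Hopf's lemma. The same conclusion then holds with $R=1$.

For $R<r<1$ we have $(r\Psi_r)_r=\beta r-\Psi_{\theta\theta}/r>0$ on this ray, because $\Psi(r,\cdot)$ is maximal at $\theta=0$. Follow the ray outwards, and then the wall up to $\theta=\pi/m$. Along this path $r\Psi_r$ is negative up to $r=R$ and increasing afterwards. This gives \eqref{H} for the dual solution. Lemma \ref{signs}(3), applied to the dual solution, also gives $g(\pi/m)>0$.

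The negative minimum of $\Psi$ is therefore attained on the ray $\theta=\pi/m$ at a radius $p\in(0,1)$. By Proposition \ref{curv} for the dual solution, $\Psi$ is nonincreasing on $[0,p]$ and nondecreasing on $[p,1]$ along this ray. Moreover $|\Psi_r|\geq\frac\beta2|r-p|$ on the closure of the interval where $\Psi<0$. Since $c\leq0$, this interval is $(e^{-\ell},1)$. This proves (1). It also gives $\|\Psi_r\|_{L^\infty}\geq\frac\beta4(1-e^{-\ell})$, and (3) follows from \eqref{grad} and $|U|=\pi(1-b^2)$.

By (1), $\nabla\Psi\neq0$ on $\Gamma$, and \eqref{graph} is a single arc over $e^{-\ell}<r<R$. Then (2) follows by reflection, using (F4) and Proposition \ref{contact}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Choose $\delta_0<\delta$ so that the bound in Proposition \ref{apriori}(3) is at most $\delta/2$. Set $\rho=e^{-\delta/m}$; for $m\geq2$ we have $\rho<b$. Let $\cG$ be the set of the patches in $\cV_m$ with $c\leq0$ and, if $m\geq2$, with $\Psi\geq0$ on $\overline{\DD_\rho}$. Let $\cG^-=\cG\cap\{c<0\}$. The set $\cG$ is closed in $\cV_m$. For $m\geq2$, Proposition \ref{apriori} shows that $\Psi>0$ on $\overline{\DD_\rho}$ for every element of $\cG$. Hence $\cG^-$ is open in $\cV_m$. By Propositions \ref{class} and \ref{apriori}, the elements of $\cG^-$ satisfy assertion (1), and those of $\cG\setminus\cG^-$ are attached.

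$\bullet$ {\it The only possible radial point of $\overline\cG$ is $(\Omega_m,\DD_b)$.} For $m=1$ this follows from Lemma \ref{rad1}, since $c>0$ at $(\Omega_*,\omega^\uparrow)$. For $m\geq2$, let $r_1\leq r_2$ be limits of the two zeros of Proposition \ref{apriori}(1). The radial limit is a patch with $\omega=1$ for $r<r_1$ and $\omega=0$ for $r>r_2$. For $r_1<r<r_2$ we have $\Psi=0$, so $\omega$ is constant there by Lemma \ref{measure}. Thus the limit is $\DD_b$, and Lemma \ref{radm} gives $\Omega=\Omega_m$.

$\bullet$ {\it The branch reaches the wall.} Let $\cC$ be the continuum of Proposition \ref{cont}. Let $A$ be the nonempty closed set of its points whose patch is $\DD_b$, and set $\mathcal O=A\cup(\cC\cap\cG^-)$.

Consider a point of $\cC$ close to a point of $A$. By Lemma \ref{radm} it has $c<0$, and $\{\Psi=0\}$ is a single curve close to $r=b$. It lies in $A$ if it is radial, and in $\cG^-$ otherwise. Hence $\mathcal O$ is open in $\cC$. The closed set $B=\cC\setminus\mathcal O$ contains $(1,\omega^\uparrow)$.

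By (F3), there is a connected set $Z\subset\cC\cap\cG^-$ whose closure meets $A$ and $B$. By the previous step, $\overline Z\cap A=\{(\Omega_m,\DD_b)\}$, and the points of $\overline Z\cap B$ are nonradial. These points lie in $\cG\setminus\cG^-$. Let $\cB_m$ be the component of $\cG^-$ containing $Z$. Its closure is compact, as in the proof of Theorem \ref{thm2}, and assertions (1) and (2) follow.

$\bullet$ {\it Proof of $(3)$.} Let $\mathcal S$ be the set of $V$-states described in (3). On $\cG^-\subset\mathcal S$ the two topologies agree, because $\nabla\Psi\neq0$ on $\Gamma$. The set $\cG^-$ is closed in $\mathcal S$, since attached patches are not in $\mathcal S$. It remains to show that it is open.

Take $(\Omega,D)\in\mathcal S$ close to a given element of $\cG^-$. Its relative stream function $\Psi$ is constant on $\partial D$, and we normalize this constant to zero. Then $\Psi$ is $C^1$-close to the stream function of the given element. So $c<0$, $D=\{\Psi>0\}$, and $\overline{\DD_\rho}\subset D$ if $m\geq2$. Also, $u$ is the Green potential in $S$ of $u\nu$, where $\nu=|\nabla\Psi|^{-1}\mathcal H^1|_{\partial D}$.

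On $\partial D\cap S$, the function $u$ can be negative only on two short arcs next to $\partial S$. The Green potential of $\nu$ restricted to these arcs is at most $\frac12$. Therefore $\|u_-\|_{L^\infty(S)}\leq\frac12\|u_-\|_{L^\infty(S)}$. Thus $u\geq0$ in $S$, and $(\Omega,D)\in\cG^-$. \qed

\section{Nonlinear stability}

\subsection{Symmetrization and a stability criterion}
Let $\omega^*$ be obtained by rearranging $\omega$, on each centered circle, into an even function of $\theta$ which is nonincreasing on $[0,\pi]$. This operation preserves $\overline\cR$ and $I$, and it does not decrease $\int x_1\omega$.

\begin{lemma}\label{sym}
We have $E(\omega)\leq E(\omega^*)$, with equality only if $\omega$ is a rotation of $\omega^*$.
\end{lemma}

\begin{proof}
The kernel \eqref{green} decreases with the angle between $x$ and $x'$, so the inequality is the Riesz inequality on the circle \cite{Ba}. Assume that equality holds. For a unit vector $e$, let $\sigma$ be the reflection across $e^\perp$, and set $d=\omega-\omega\circ\sigma$ on $\{x\cdot e>0\}$. Polarization replaces $d$ by $|d|$ and leaves $\omega^*$ unchanged. It increases $E$ by
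$$
\frac12\iint\big(G(x,x')-G(x,\sigma x')\big)\big(|d(x)d(x')|-d(x)d(x')\big)\,dx\,dx' ,
$$
where the first factor is positive. So $d$ has one sign, for every $e$. Moreover, $\int(x\cdot e)\,d\,dx=e\cdot\int_\DD x\,\omega\,dx$. If the vector $\int x\,\omega$ vanishes, then $d=0$ for all $e$ and $\omega$ is radial. Otherwise we rotate this vector onto the positive axis. Then $d\geq0$ when $e_1>0$ and $d=0$ when $e_1=0$, which means that $\omega=\omega^*$.
\end{proof}

\begin{lemma}\label{crit}
Let $\cM\subset\cR$ be a compact set on which $E$ and $I$ are constant. Assume that, for some $\eps_0>0$, every $\omega\in\overline\cR$ with these values of $E$ and $I$ and with $\dist(\omega,\cM)\leq\eps_0$ belongs to $\cM$. Then $\cM$ is stable.
\end{lemma}

\begin{proof}
Otherwise there are $\eps\in(0,\eps_0]$ and solutions $\omega_n$ with $\dist(\omega_n(0),\cM)\to0$ which reach the distance $2\eps$. Let $\rho_n(t)\in\cR$ be the transport, by the flow of $\omega_n$, of a point of $\cM$ nearest to $\omega_n(0)$. Then $\|\rho_n(t)-\omega_n(t)\|_{L^2}$ is independent of $t$ and tends to zero. By continuity, there are times $t_n$ with $\dist(\rho_n(t_n),\cM)=\eps$.

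A weak limit of $\rho_n(t_n)$ is within distance $\eps$ of $\cM$. It has the prescribed values of $E$ and $I$, since these functionals are weakly continuous and conserved by $\omega_n$. So it lies in $\cM\subset\cR$. The convergence is then strong, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}(1)}
Let $\mathcal K=\{\omega\in\overline\cR:I(\omega)=I_0\}$ and $0\leq\eps\leq1$. The functional $E(\omega)+2\eps\int x_1\omega$ has maximizers on $\mathcal K$, and by symmetrization at least one of them lies in $K_1$. Let $\omega$ be any such maximizer. Since $\mathcal K$ is convex, $\omega$ maximizes $\omega'\mapsto\int\omega'(G\omega+\eps x_1)$ on $\mathcal K$.

The maximum of this linear functional on $\overline\cR\cap\{I=t\}$ is a concave function of $t\in[I(\omega^\downarrow),I(\omega^\uparrow)]$. It has a supergradient $-\Omega/2$ at the interior point $I_0$, which says that $(\Omega,\omega)$ is an $\eps$-solution. Comparing $\omega$ with $\omega^\downarrow$ and $\omega^\uparrow$ bounds $|\Omega|$ in terms of $\omega_0$ and $I_0$ only.

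Letting $\eps\downarrow0$, we obtain a limit solution which maximizes $E$ on $\mathcal K$. It is nonradial by Lemma \ref{rad1}, since $\omega^\downarrow,\omega^\uparrow\notin\mathcal K$. So the set $\cM$ of the nonradial maximizers on $\mathcal K$ is nonempty. By Lemma \ref{sym} and the case $\eps=0$, its elements are rotations of elements of $\cV_1$. In particular they lie in $\cR$, and $\cM$ is the set in the statement.

By Lemma \ref{rad1} again, a weak limit of elements of $\cM$ cannot be radial. Hence $\cM$ is compact. It is therefore at a positive distance from the closed set of radial functions, and Lemma \ref{crit} applies. \qed

\subsection{Proof of Theorem \ref{thm3}(2)}
For $D=\DD_+$, $\Omega=\frac14$ and $c=0$, we have $\Psi=\frac12G(\operatorname{sign}x_1)$. This function is positive exactly on $\DD_+$, so $\DD_+$ is a $V$-state, and it is clearly attached. We check the assumption of Lemma \ref{crit} for the set $\cM$ of its rotations.

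Let $0\leq\omega\leq1$ have the same integral and angular momentum as $\chi_{\DD_+}$, and set
$$
\tau(r)=\frac12\int_0^{2\pi}\omega\,d\theta,\qquad a=\tau-\frac\pi2,\qquad M(r)=\int_0^ra(r')\,r'dr' .
$$
The constraints give $M(1)=0$ and $\int_0^1rM\,dr=0$. Let $\omega^\sharp$ be the characteristic function of $\{|\theta|<\tau(r)\}$. The function $G(\omega^\sharp+\omega^*)$ is even in $\theta$ and nonincreasing on $[0,\pi]$. Hence
\begin{equation}\label{sharp}
E(\omega^\sharp)-E(\omega^*)=\int(\omega^\sharp-\omega^*)\,G(\omega^\sharp+\omega^*)\geq0 .
\end{equation}
If $\omega^\sharp$ is nonradial, the monotonicity is strict, and equality forces $\omega^*=\omega^\sharp$.

$\bullet$ {\it An upper bound for the energy.} By \eqref{green}, with $\tau=\tau(r)$ and $\tau'=\tau(r')$,
$$
\frac\pi2E(\omega^\sharp)=\int_0^1\Big(\frac{\pi r^2}4+M\Big)^2\frac{dr}r+\frac12\iint\big(A(\tau-\tau')-A(\tau+\tau')\big)\,rr'\,dr\,dr',
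$$
where $A(t)=\sum_{n\geq1}n^{-2}G_n(r,r')\cos nt$. For $r\neq r'$, the function $F=-A'$ vanishes at $0$ and $\pi$. It is concave on $[0,\pi]$, because the kernel \eqref{green} decreases with the angle. The Green function of $-\partial_t^2$ on $(0,\pi)$ is at least $\frac1\pi\sin t\sin t'$, so
$$
F(t)\geq\frac{\sin t}\pi\int_0^\pi(-F'')\sin t'\,dt'=\frac{G_1}2\sin t .
$$
Write $a'=a(r')$. Compared with the case $a\equiv0$, the quantity $\frac12\big(A(\tau-\tau')-A(\tau+\tau')\big)$ is therefore smaller by at least
$$
\frac{G_1}4\big(2-\cos(a-a')-\cos(a+a')\big)=\frac{G_1}2(1-\cos a\cos a')\geq\frac{G_1}4\big(\sin^2a+\sin^2a'\big).
$$
Since $\int_0^1G_1(r,r')\,r'dr'=\frac23r(1-r)$, we obtain
\begin{equation}\label{energy}
\frac\pi2\big(E(\omega^\sharp)-E(\chi_{\DD_+})\big)\leq\|M\|^2-\frac13\int_0^1r^2(1-r)\sin^2a\,dr,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2((0,1),dr/r)$.

$\bullet$ {\it A spectral inequality.} Let $f$ be Lipschitz, with $f(0)=0$ and $\int_0^1rf\,dr=0$. We claim that
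\begin{equation}\label{spec}
\|f\|^2\leq\frac3{11}\int_0^1(1-r)f'^2\,dr .
\end{equation}
The operator $f\mapsto-r((1-r)f')'$ is symmetric in $L^2(dr/r)$ on the polynomials vanishing at $0$. It is triangular on them, with diagonal entries $j^2$, $j\geq1$. So it has an orthonormal basis of polynomial eigenfunctions $e_j$, starting with $e_1=\sqrt2\,r$ and $e_2=4r-6r^2$.

If $f=\sum f_je_j$, Bessel's inequality gives $\int(1-r)f'^2\geq\sum j^2f_j^2$. Since $r^2=\frac{\sqrt2}3e_1-\frac16e_2$, the constraint implies $f_2^2=8f_1^2$. Hence $f_1^2+4f_2^2=\frac{11}3(f_1^2+f_2^2)$, and \eqref{spec} follows.

$\bullet$ {\it Conclusion.} Set $\mathcal N(a)=\int_0^1r^2(1-r)a^2dr=\int_0^1(1-r)M'^2dr$. Split $a=a_1+a_2$ with $a_2=a\chi_{\{|a|>1/2\}}$, and split $M=M_1+M_2$ accordingly. As $\dist(\omega,\cM)\to0$, we have $\int|a|r\,dr\to0$, so the measure of $\{|a|>\frac12\}$ tends to zero. By the Cauchy--Schwarz inequality,
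$$
\|M_2\|^2\leq\mathcal N(a_2)\int_{\{|a|>1/2\}}\frac{\log(1/r)}{1-r}\,dr=o(1)\,\mathcal N(a).
$$
The function $M_1-\lambda r^2$ satisfies the constraint in \eqref{spec} for some $|\lambda|\leq C\|M_2\|$. Therefore
$$
\|M\|^2\leq\frac3{11}\mathcal N(a_1)+o(1)\,\mathcal N(a).
$$
We also have $\sin^2a\geq\frac{10}{11}a^2$ for $|a|\leq\frac12$, and $\sin^2a\geq\frac4{\pi^2}a^2$ for $|a|\leq\frac\pi2$. The right-hand side of \eqref{energy} is thus at most $-\big(\frac1{33}-o(1)\big)\mathcal N(a)$.

Suppose now that $\omega$ is close to $\cM$ and that $E(\omega)=E(\chi_{\DD_+})$. Since $E(\omega)\leq E(\omega^*)\leq E(\omega^\sharp)$, we must have $a=0$, with equality in \eqref{sharp} and in Lemma \ref{sym}. So $\omega$ is a rotation of $\omega^*=\omega^\sharp=\chi_{\DD_+}$, and Lemma \ref{crit} completes the proof. \qed

\end{document}
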